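\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\codim}{codim}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The branch-and-cut complexity of Tseitin's parity systems is $n^{\Theta(\log n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how well branching and cutting planes can prove that the degrees of a graph have an even sum. Tseitin's encoding of this fact has been a test case for integer programming proofs since 1987. It has branch-and-bound proofs, and also Chv\'atal-Gomory proofs, of size $n^{O(\log n)}$. We prove a matching lower bound of $n^{\Omega(\log n)}$ on explicit graphs of bounded degree and on random regular graphs of large constant degree. The bound holds for branch-and-cut with arbitrary split disjunctions and split cuts, whatever their sparsity and coefficients. In particular it holds for the Stabbing Planes and Cutting Planes proof systems. Interpolation does not apply to these instances. Our proof is geometric: an adversary maintains a log-concave distribution and limits the number of lattice directions in which it is thin.
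\end{abstract}

\section{Introduction}
Let $P$ be a rational polytope in $\R^p$. This paper is about the size of certificates for the statement
\begin{equation}\label{eq:main}
P\cap\Z^p=\emptyset .
\end{equation}
Integer programming solvers produce such certificates by branching, by cutting, or by both. Basu, Conforti, Di Summa and Jiang~\cite{BCDJ1,BCDJ2} compared these three approaches quantitatively. They showed in~\cite{BCDJ2} that the combination can be exponentially better than its parts, and that branching on general splits is strong enough to absorb all split cuts. They also examined the simplest parity obstruction, Jeroslow's equation $2\sum_i x_i=p$ with $p$ odd. It is hard for sparse disjunctions, but one dense disjunction disposes of it.

This leaves the question of how well the unrestricted method handles parity when the obstruction is spread over many local constraints. The standard instance is due to Tseitin~\cite{Tseitin}. It asks for a subgraph with an odd number of vertices of odd degree, the parity at each vertex being prescribed by a few inequalities. It is exponentially hard for resolution~\cite{Urquhart}, and Cook, Coullard and Tur\'an~\cite{CCT} conjectured that it is hard for Chv\'atal-Gomory cuts as well.

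An exponential lower bound turned out to be false. For $n$-vertex graphs of bounded degree, Beame et al.~\cite{Beame} found branch-and-bound proofs of size $n^{O(\log n)}$, and Dadush and Tiwari~\cite{DT} converted them into Chv\'atal-Gomory proofs. These proofs enumerate the number of chosen edges across a bisection, and then recurse on the half that has the wrong parity. We show that their size is optimal up to the constant in the exponent.

We know of no superpolynomial size lower bound for these instances in the literature, even for Chv\'atal-Gomory cuts alone. There are linear lower bounds on rank and cutting plane depth~\cite{BGHMP,Fleming}, and polynomial lower bounds on branch-and-bound size~\cite{DGGM}. The exponential bounds for general branch-and-bound in~\cite{DT,DDM} use exponentially many inequalities or continuous variables. Those for compact pure integer programs~\cite{Fleming,GP} go through monotone circuits, following Pudl\'ak~\cite{Pudlak}. That route is closed here, because the associated monotone problem is easy~\cite{DT}.

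\subsection{Framework for mathematical analysis}
We use the proof model of~\cite{BCDJ2}. A {\em split disjunction} is a pair of halfspaces $\ip{\pi}{x}\le\pi_0$ and $\ip{\pi}{x}\ge\pi_0+1$, with $\pi$ and $\pi_0$ integral. A {\em split cut} for a convex set is a rational inequality valid for its intersections with both halfspaces of some split disjunction. Chv\'atal-Gomory cuts and lift-and-project cuts are split cuts.

\begin{definition}
A {\em branch-and-cut proof} of~\eqref{eq:main} is a rooted tree of polytopes whose root is $P$ and whose leaves are empty. An internal node has either two children, obtained from a split disjunction, or one child, obtained by adding a split cut. A proof with nodes of the first kind only is a {\em branch-and-bound proof}, and one with nodes of the second kind only is a {\em cutting plane proof}. The {\em size} is the number of nodes.
\end{definition}

Branch-and-bound proofs are called Stabbing Planes refutations in~\cite{Beame}. Nothing is assumed about how disjunctions and cuts are selected, so a lower bound applies to every selection rule.

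\begin{definition}
Let $G$ be a connected loopless multigraph, and let $b:V(G)\to\{0,1\}$ be {\em odd}, meaning that $\sum_v b(v)$ is odd. The congruences $\sum_{e\in\delta(v)}x_e\equiv b(v)\pmod 2$, $v\in V(G)$, have no common solution. The {\em Tseitin polytope} $P(G,b)$ consists of the points $x\in[0,1]^{E(G)}$ with
\[
\sum_{e\in D}(1-x_e)+\sum_{e\in\delta(v)\setminus D}x_e\ge1
\qquad\text{for all $v$ and all $D\subseteq\delta(v)$ with $|D|\not\equiv b(v)\pmod 2$.}
\]
For a set of vertices, take the convex hull of the 0/1 points that satisfy the congruences at these vertices. Let $P_k(G,b)$ be the intersection of these hulls over all sets of at most $k$ vertices.
\end{definition}

We have $P_k(G,b)\subseteq P_1(G,b)=P(G,b)$, the equality being due to Jeroslow~\cite{Jeroslow}. If $G$ has $n$ vertices and bounded degree, then $P(G,b)$ has $O(n)$ variables and $O(n)$ inequalities. We write $3G$ for the multigraph in which every edge of $G$ is replaced by three parallel edges.

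\subsection{Our Results}

\subsubsection{The lower bound.} Our main theorem applies to every graph of polynomially large treewidth, after its edges are tripled. Grids and expanders are examples. It allows the proof to start from the integer hulls of all subsystems on up to a constant times the treewidth many vertices.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Fix $\epsilon>0$, and let $G$ be a connected graph with $m$ edges and treewidth $w\ge m^\epsilon$, where $m$ is sufficiently large. For every odd $b$ and every $1\le k\le w/8$, every branch-and-cut proof for $P_k(3G,b)$ has size at least $w^{c\log w}$.
\end{theorem}

\subsubsection{The exact order of growth.} Together with the upper bound of~\cite{Beame,DT}, this determines the complexity of all three methods.

\begin{theorem}\label{thm:tight}
In each of the following cases, and for every odd $b$, the smallest Chv\'atal-Gomory proof, split cut proof, branch-and-bound proof and branch-and-cut proof for $P(G',b)$ all have size $n^{\Theta(\log n)}$.
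\begin{enumerate}[(i)]
\item $G'=3G$, where $G$ is a connected $n$-vertex graph of bounded degree and treewidth $n^{\Omega(1)}$.
\item $G'$ is a random $d$-regular graph on $n$ vertices, where $d$ is a sufficiently large constant. Here the statement holds with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

The difficulty lies in the formulation. If one adds integer variables $z_v$ and equations $\sum_{e\in\delta(v)}x_e=2z_v+b(v)$, a single split on $\sum_e x_e-\sum_v z_v$ proves infeasibility. No combination of splits in the original variables recovers this argument at polynomial cost.

We have not optimized $c$, which is very small. Our argument uses the parallel edges, and it does not cover cubic graphs or the untripled planar grid.

\paragraph{Idea of the proof.} An adversary descends the tree while holding a random point $g$, distributed as a Gaussian restricted to a polyhedron. Let $T$ be a small power of $w$. In each round the adversary conditions $g$ on $O(\log T)$ bits of information and fixes a small set of variables. This divides the expected size of the relevant part of the tree by $T$.

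When $g$ becomes thin in a lattice direction, the adversary moves to a lattice hyperplane. This may halve the number of vertices at which the violated congruence can lie. An entropy argument shows that it happens only $O(1)$ times per round on average. All other resources also decay by a constant factor per round. The adversary therefore survives $\Omega(\log T)$ rounds.

Several ingredients are familiar. Keeping the violated congruence in a large component is the usual argument for resolution~\cite{Urquhart}. Splitting a linear form into a head and a tail is standard for threshold functions~\cite{Servedio}. Anticoncentration of Littlewood-Offord type was applied to branching in~\cite{BCDJ2,DGGM}, and charging a node to its smaller subtree appears in~\cite{Fleming}. Our regularization step resembles density restoration in lifting theorems~\cite{GPW}.

\section{Proofs}

\subsection{Preliminaries}
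It suffices to prove Theorem~\ref{thm:main} for branch-and-bound, by an argument from~\cite{BCDJ2}. Scale a cut to $\ip ax\le a_0$ with integral data, and branch on it. The split that produced the cut then divides the side $\ip ax\ge a_0+1$ into two empty sets. So each cut can be replaced by two splits.

Let $E=E(G)$, and put
\[
T=\lfloor (w/4)^{1/500}\rfloor,\qquad R=\lfloor(\ln T)/10\rfloor .
\]
We assume that there is a branch-and-bound proof with $s<T^R/10$ splits, and derive a contradiction. Throughout, $T$ is large and $m\le T^{O(1/\epsilon)}$. A probability is {\em negligible} if it is at most $\exp(-T^{\Omega(1)})$. It stays negligible when multiplied by a polynomial in $s$ and $T$. Vector norms are Euclidean. We use Hoeffding's inequality and the following known facts.

\begin{enumerate}[(F1)]
\item If a Gaussian with covariance $\sigma^2I$ is restricted to a convex set, its covariance is at most $\sigma^2I$. Each affine function of it is constant or has a log-concave density~\cite{BL}.
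\item Let $Z$ be a log-concave real variable with mean $0$ and variance $1$. Its density is at most $1$, $\Pr[Z>0]\ge1/e$, and $\Pr[|Z|>x]\le e^{1-x}$. The function $x\mapsto\Pr[Z>x]$ is log-concave~\cite{LV}.
\item Suppose that $j$ terms of a sum of independent variables each give probability at most $7/8$ to every interval of length $\beta$. Then the sum gives probability $O(j^{-1/2})$ to every such interval~\cite{Rogozin}.
\item If all nonzero dual vectors of a $j$-dimensional Euclidean lattice have length at least $\rho$, then its covering radius is at most $j/(2\rho)$~\cite{Banaszczyk}.
\item $G$ has a set $C_0$ of at least $w/4$ vertices, called {\em terminals}, such that any two $j$-element subsets of $C_0$ are joined by $j$ disjoint paths~\cite{HW}.
\end{enumerate}

\paragraph{Bundles.} Subtract $\frac12$ from every variable. A {\em lattice point} is now a point with all coordinates in $\frac12+\Z$. Each split has the form $f\le0$ or $f\ge1$, where $f$ is affine and integer valued on lattice points.

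The three coordinates belonging to $e\in E$ form a {\em bundle} $x_e\in\R^3$. For $Y\subseteq E$, let $\R^Y$ be the space of vectors supported on the bundles in $Y$, and let $x_Y$ be the projection of $x$ to it. A {\em state} is an element of $\{\pm\frac12\}^3$. The {\em parity} of a bundle of a lattice point is $\sum_j(x_{e,j}+\frac12)\bmod2$.

\begin{lemma}\label{lem:states}
Fix a parity, and let $\xi\in\R^3$ with $|\xi|\le\frac14$. There is a distribution on the four states of this parity with mean $\xi$. If $|\xi|\le\frac1{10}$, each state has probability at least $\frac18$. Consequently, for each $a\in\R^3$, some state $z$ of this parity has $\ip az\ge|a|/4$.
\end{lemma}
\begin{proof}
The four states satisfy $\sum z=0$ and $\sum zz^{\top}=I$. Give $z$ probability $\frac14+\ip z\xi$.
\end{proof}

Let $\X_v$ be the set of lattice points that satisfy all congruences except the one at $v$. It is nonempty because $G$ is connected, and membership depends only on the parities of the bundles. It is a coset of the lattice $\Lambda$ of integer vectors whose sum at every vertex is even. The lattice $\Lambda$ contains all even integer vectors. Write $\Lambda(U)=\Lambda\cap U$ for a subspace $U$, and $\Lambda(Y)=\Lambda\cap\R^Y$.

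Let $|Y|\le T^{420}$. By (F5), the components of $G-Y$ cannot be divided into two groups that each contain more than $|Y|$ terminals. Hence one component, the {\em main component}, contains all but at most $|Y|$ terminals.

An assignment of states to $Y$ is {\em consistent} if it extends to a point of $\X_v$ for $v$ in the main component of $G-Y$. The choice of $v$ is immaterial, since we can change the parities along a path in that component. Restrictions of consistent assignments are consistent. A consistent assignment extends consistently to any larger set of at most $T^{420}$ bundles.

\begin{lemma}\label{lem:central}
Let $|J|\le T^{412}$. Suppose that $x_J$ is consistent and that $|x_e|\le\frac14$ for $e\notin J$. Then $x$ lies in the translated polytope $P_k(3G,b)$. Moreover, if $|H|\le T^{38}$, then $x_{J\cup H}$ is a convex combination of consistent assignments that extend $x_J$.
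\end{lemma}
\begin{proof}
Let $v$ be in the main component of $G-J$. Take the parities of a point of $\X_v$ that extends $x_J$, and apply Lemma~\ref{lem:states} outside $J$. This writes $x$ as a convex combination of points of $\X_v$ that consist of states and extend $x_J$. For the first claim, choose $v$ outside the given $k$ vertices. For the second, choose it in the main component of $G-(J\cup H)$.
\end{proof}

The next lemma says that a few equations cannot locate the violated congruence. Call terminals $v,v'$ {\em $U$-equivalent} if the subspace $U$ meets $\X_v-\X_{v'}$.

\begin{lemma}\label{lem:candidates}
Let $\R^E=U_0\supseteq\dots\supseteq U_t$ be rational subspaces, with $t\le R$. Suppose that $U_t$ is a subspace of $\R^{E\setminus J}$ of codimension at most $6R$, where $|J|\le T^{412}$. Let $C_{j+1}$ be a largest $U_{j+1}$-equivalence class within $C_j$. Then $|C_t|\ge T^{499}$.
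\end{lemma}
\begin{proof}
Let $C^*$ be the set of terminals in the main component of $G-J$. The {\em boundary} of an integer vector is the set of vertices at which its sum is odd. Let $\mathcal K_j$ be the group, under symmetric difference, of subsets of $C^*$ that are boundaries of integer vectors in $U_j$.

Every even subset of $C^*$ is the boundary of an integer vector in $\R^{E\setminus J}$. The quotient of the integer vectors of this space by those of $U_t$ is free of rank at most $6R$. Hence $[\mathcal K_0:\mathcal K_t]\le2^{6R}\le T^{1/2}$.

The set $C_j\cap C^*$ meets at most $[\mathcal K_j:\mathcal K_{j+1}]$ classes of $U_{j+1}$-equivalence. So $|C_{j+1}|\ge(|C_j|-|J|)/[\mathcal K_j:\mathcal K_{j+1}]$, and therefore $|C_t|\ge T^{-1/2}|C_0|-R|J|\ge T^{499}$.
\end{proof}

\subsection{Positions}

\begin{definition}
A {\em position} consists of the following data.
\begin{itemize}
\item A set $J\subseteq E$. The bundles in $F=E\setminus J$ are {\em free}.
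\item An affine space $A$ whose direction space $U$ is a rational subspace of $\R^F$, and a rational subspace $S\subseteq U$.
\item A number $\sigma\ge T^{10}$ and a random point $g\in A$. Its law is a Gaussian on $A$ with covariance $\sigma^2I$, restricted to a polyhedron that is full dimensional in $A$ and invariant under translation by $S$.
\end{itemize}
\end{definition}

Codimensions are taken in $\R^F$. Let $\mu$ and $\Sigma$ be the mean and covariance of $g$, and let $\Pi$ be the orthogonal projection onto $S$. The component $\Pi(g-\mu)$ is a Gaussian with covariance $\sigma^2\Pi$, independent of the rest of $g$. For an affine function $\ell$, let $\sd(\ell)$ be the standard deviation of $\ell(g)$, and put
\[
\ell^S=\Pi\nabla\ell,\qquad \|\ell\|=\max_{e\in F}|\ell^S_e|.
\]
We will often use that $\sd(\ell)\ge\sigma|\ell^S|$.

Two random operations turn a position into another one.
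\begin{itemize}
\item To {\em pin} $Y\subseteq F$, first subtract from $g$ the component of $g-\mu$ in $S\cap\R^Y$. This component is an independent centered Gaussian. Then draw the value of $g_Y$ and condition on it. Add $Y$ to $J$, and intersect $U$ and $S$ with $\R^{F\setminus Y}$. On the remaining free bundles, the effect is the same as conditioning on the original $g_Y$.
\item To {\em slice} along a linear function that is nonzero and integer valued on $\Lambda(U)$, draw its value at $g$ and condition on it. Intersect $U$ and $S$ with its kernel.
\end{itemize}

Let $\ent(g)$ be the differential entropy of $g$ on $A$. We track two potentials:
\begin{align*}
\Psi&=3|F|\ln(\sigma\sqrt{2\pi e})-\ln\det\Lambda(F)-\ent(g)+\ln\det\Lambda(U)-9\codim U\cdot\ln T,\\
\Theta&=\ln\det(S\cap\Z^{3m})+\codim S.
\end{align*}
Apart from its last term, $\Psi$ compares the number of lattice points covered by $g$ with the number covered by an unrestricted Gaussian. Let $\Delta(Y)$ be the expected decrease of $\Psi$ when $Y$ is pinned.

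A {\em thin pair} $(Y,a)$ consists of $Y\subseteq F$ and a linear function $a$ that maps $\Lambda(U\cap\R^{F\setminus Y})$ onto $\Z$ and has $\sd(a)<T^7$.

\begin{lemma}\label{lem:potential}
The following hold in every position.
\begin{enumerate}[(i)]
\item Let $\sigma_1^2,\dots,\sigma_d^2\le\sigma^2$ be the nonzero eigenvalues of the covariance of $g_Y$, and let $r=3|Y|-d$. Then
\[
\Delta(Y)\ge\sum_{j=1}^d\ln\frac\sigma{\sigma_j}+
\begin{cases}r\ln T&\text{if }r>0,\\ \ln\,[\Lambda(F):\Lambda(U)+\Lambda(F\setminus Y)]&\text{if }r=0.\end{cases}
\]
\item $\Psi\ge\codim U\cdot\ln T$, and $\sd(\ip a\cdot)\ge\sigma e^{-\Psi}|a|$ for all $a\in U$.
\item If $(Y,a)$ is thin, pinning $Y$ and then slicing along $a$ decreases $\Psi$ by at least $\ln T$ in expectation.
\item $\Theta\ge0$. Pinning does not increase $\Theta$, and the slice in (iii) increases it by at most $1$. If a free coordinate vector has distance more than $T^{-200}$ from $S$, pinning its bundle decreases $\Theta$ by at least $T^{-400}/2$.
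\end{enumerate}
\end{lemma}
\begin{proof}
(i) The quantity $\ent(g)-\ln\det\Lambda(U)$ is the entropy of $g$ in the coordinates given by a basis of $\Lambda(U)$. Choose a basis that extends one of $\Lambda(U\cap\R^{F\setminus Y})$, and apply the chain rule. Also $\det\Lambda(F)=\det\Lambda(F\setminus Y)\det\Lambda(F)_Y$, and pinning decreases $\codim U$ by $r$. Hence
\begin{equation}\label{eq:drop}
\Delta(Y)=3|Y|\ln(\sigma\sqrt{2\pi e})-\ent(g_Y)+\ln\frac{\det\Lambda(U)_Y}{\det\Lambda(F)_Y}-9r\ln T .
\end{equation}
We have $\ent(g_Y)\le\sum_j\ln(\sigma_j\sqrt{2\pi e})$. If $r=0$, the ratio of determinants is the stated index. If $r>0$, the ratio is at least $2^{-r}$, because $r$ doubled coordinate vectors complete $\Lambda(U)_Y$ to a full rank sublattice of $\Lambda(F)_Y$. The claim follows from $\sigma\ge T^{10}$.

(ii) Apply (i) to $Y=F$, for which $\Delta(F)=\Psi$.

(iii) Pinning does not increase $\E\Psi$, by (i). By the chain rule, the slice changes $\E\Psi$ by $\ent(a(g)\mid g_Y)-9\ln T\le\ln(T^7\sqrt{2\pi e})-9\ln T\le-\ln T$.

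(iv) A lattice of integer vectors has determinant at least $1$. Suppose a linear function $a$ is nonzero and integer valued on $S\cap\Z^{3m}$. Passing to its kernel multiplies the determinant by at most $|a^S|$. For a coordinate function, $|a^S|^2$ is $1$ minus the squared distance of the coordinate vector from $S$, and deleting the coordinate preserves $\codim S$. If instead the coordinate vanishes on $S$, deleting it decreases $\codim S$ by $1$. This proves the claims on pinning. For the slice, use the function $2a$, which is integer valued and has $|2a^S|\le2T^7/\sigma\le1$.
\end{proof}

\begin{definition}
A position is {\em $q$-regular} if it satisfies the following conditions.
\begin{enumerate}[(R1)]
\item Every free coordinate vector is within distance $T^{-200}$ of $S$.
\item $\Delta(Y)<\ln2$ whenever $|Y|\le T^{132}$.
\item $\Delta(Y)<\ln T$ whenever $|Y|\le q$.
\item There is no thin pair $(Y,a)$ with $|Y|\le q$.
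\end{enumerate}
\end{definition}

By Lemma~\ref{lem:potential}(i), a $q$-regular position satisfies
\begin{align}
&\Lambda(F)=\Lambda(U)+\Lambda(F\setminus Y)&&\text{if }|Y|\le T^{132},\label{eq:small}\\
&[\Lambda(F):\Lambda(U)+\Lambda(F\setminus Y)]<T\quad\text{and}\quad\Sigma_{YY}\succeq(\sigma/T)^2I&&\text{if }|Y|\le q.\label{eq:large}
\end{align}
Condition (R1) allows us to change a few bundles at will while moving inside $S$. Put $\eta=T^{-133}$.

\begin{lemma}\label{lem:lift}
Assume (R1), and let $Y\subseteq F$ with $|Y|\le T^{132}$. Then $\Pi_{YY}$ is invertible, and $\Pi_{YY}^{-1}$ is within $\eta$ of the identity in operator norm. For $z\in\R^Y$, the vector $L_Yz:=\Pi\,\Pi_{YY}^{-1}z\in S$ agrees with $z$ on $Y$, and
\[
|\Pi z-z|\le\eta|z|,\qquad|L_Yz-z|\le\eta|z|.
\]
For $x\in S$, the vector $x-L_Yx_Y$ is the orthogonal projection of $x$ onto $S\cap\R^{F\setminus Y}$.
\end{lemma}
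\begin{proof}
By (R1), $|z-\Pi z|\le\sqrt{3|Y|}\,T^{-200}|z|\le\eta|z|/2$. This also gives the claim on $\Pi_{YY}$. The vector $L_Yz-z$ is the part outside $Y$ of $(\Pi-I)\Pi_{YY}^{-1}z$, so its norm is at most $\eta|z|$. Finally, the range $\Pi\R^Y$ of $L_Y$ is orthogonal to $S\cap\R^{F\setminus Y}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{definition}
Suppose that the constant value of $x_J$ on $A$ is a consistent assignment. An affine function $\ell$ is a {\em surrogate} for an inequality $f\le0$ if there is a set $H$ of at most $T^{38}$ bundles with two properties: $f-\ell$ depends only on $x_{J\cup H}$, and $f-\ell\le0$ on every consistent assignment to $J\cup H$ that extends the one on $J$.
\end{definition}

A surrogate remains one when the assignment on $J$ is extended consistently.

\begin{definition}\label{def:stage}
A {\em stage at time $t\le R$} consists of a position, an integer $N\ge0$ and a path starting at the root of the tree. Put
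\[
K=T^{38}500^{-t},\qquad q=T^{411}4^{-N-t}.
\]
We require the following.
\begin{enumerate}[(a)]
\item $\sigma=T^{11}4^{-t}$, the position is $q$-regular, and $\Psi+N\ln T\le6t\ln T$.
\item $|J|\le tT^{411}$, $\codim S\le4tT^5$, $\Theta\le4tT^6$ and $|\mu_F|\le tT^{16}$.
\item The value of $x_J$ on $A$ is consistent, and $A$ meets $\X_v$ for every $v\in C_t$. Here $C_t$ is defined as in Lemma~\ref{lem:candidates} from the direction spaces at times $0,\dots,t$.
\item For each split $i$ that the path passes through, we are given a surrogate $\ell_i$ for the inequality that the path follows.
\end{enumerate}
The {\em weight} $w_i$ of such a split is $1$ plus the number of splits in the subtree of the child that the path does not enter. Its {\em risk} is $p_i=\Pr[\ell_i(g)+K\|\ell_i\|>0]$. The {\em cost} of the stage is
\[
\Phi=(\text{number of splits in the subtree at the end of the path})+\sum_iw_ip_i .
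\]
\end{definition}

The choice of $R$ ensures that $\sigma\ge T^{10}$, $K\ge T^{37}$ and $q\ge T^{410}$. Also $|\mu_F|\le T^{17}$, and $|C_t|\ge T^{499}$ by Lemmas~\ref{lem:candidates} and~\ref{lem:potential}(ii). By (F2),
\begin{equation}\label{eq:slack}
p_i\le\tfrac1{10}\quad\Longrightarrow\quad\ell_i(\mu)+K\|\ell_i\|\le-\sd(\ell_i)/4 .
\end{equation}

\begin{prop}\label{prop:round}
A stage at time $t<R$ with cost $\Phi\ge\frac1{10}$ can be continued to a stage at time $t+1$ with cost at most $\Phi/T$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $J=\emptyset$, $A=U=S=\R^E$, a centered Gaussian $g$, $N=0$, and the path consisting of the root. Here $\Psi=\Theta=0$ and all $\Delta(Y)$ vanish. There is no thin pair, because a function that is nonzero and integer valued on $\Lambda(E\setminus Y)$ has gradient of norm at least $\frac12$. This is a stage at time $0$ with cost $s<T^R/10$.

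By Proposition~\ref{prop:round}, we reach a stage with $\Phi<\frac1{10}$. Its path ends in a leaf, and~\eqref{eq:slack} applies to every split on the path. Let $Y=\{e\in F:|\mu_e|>\frac1{10}\}$. Then $|Y|\le100T^{34}$ and $\sum_{e\in Y}|\mu_e|\le10T^{34}$.

The point $x=\mu-L_Y\mu_Y$ satisfies the hypothesis of Lemma~\ref{lem:central}. Moreover,
\[
\ell_i(x)\le\ell_i(\mu)+10T^{34}\|\ell_i\|+\eta T^{17}|\ell_i^S|\le0
\]
for every $i$. By Lemma~\ref{lem:central} and the definition of a surrogate, $x$ lies in the polytope and satisfies every inequality on the path. So the leaf is not empty, a contradiction. Hence $s\ge T^R/10=w^{\Omega(\log w)}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:round}}
Steps 1 to 4 choose the new path and its surrogates. Step 5 restores regularity. Step 6 translates the distribution so that condition (c) holds again. Put $M=\lfloor K/4\rfloor$.

\paragraph{Step 1: shrinking.} Call a split on the path {\em settled} if $p_i\le T^{-2}$. Replace $g$ by $\mu+(g-\mu)/4$ and $\sigma$ by $\sigma/4$. This does not increase $\Psi$. Condition (R1) and statements~\eqref{eq:small} and~\eqref{eq:large} still hold, and (R4) holds with $T^7/4$ in place of $T^7$. From now on, all unprimed notation refers to this shrunken position, except that $p_i$ keeps its value.

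For a settled split, let $\theta=-\ell_i(\mu)-K\|\ell_i\|$. By~\eqref{eq:slack}, $\theta$ is at least the new value of $\sd(\ell_i)$. Before shrinking, $\ell_i(g)-\ell_i(\mu)$ exceeded $\theta$ with probability $p_i$. By (F2), it exceeded $2\theta$ with probability at most $ep_i^2$. Hence, after shrinking,
\begin{equation}\label{eq:shrunk}
\Pr\bigl[\ell_i(g)+K\|\ell_i\|+\sd(\ell_i)/2>0\bigr]\le ep_i^2 .
\end{equation}

The following splits are {\em live}: the unsettled splits on the path, all splits in the subtrees that hang off the path at those splits, and all splits in the subtree at the end of the path. There are at most $T^2\Phi$ of them.

Give each live split a {\em default child}. On the path, this is the child that the path enters. Elsewhere, it is a child with the larger subtree. Write the split as $f_i\le0$ for the default child and $f_i\ge1$ for the other one. Let $w_i$ be $1$ plus the number of splits in the subtree of the other child. Each live split is counted in at most $2+\log_2s$ of these weights, so
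\[
W:=\sum_{i\text{ live}}w_i\le T^3\Phi .
\]

\paragraph{Step 2: popular bundles.} For each live $i$, write
\[
(\nabla f_i)_F=u_i+h_i+\tau_i ,
\]
where $u_i\in\R^F$ is orthogonal to $S$, $h_i$ is supported on a set $B_i$ of exactly $T^{88}$ free bundles, and $|\tau_i|$ is as small as possible over all such choices. Then $\tau_i\in S$, and $\tau_i$ vanishes on $B_i$. Put $\beta_i=\min_{e\in B_i}|h_{i,e}|$. Exchanging one bundle of $B_i$ shows that $|\tau_{i,e}|\le\beta_i$ for all $e$.

Let $Q$ be the set of bundles $e$ with $\sum_{i:\,e\in B_i}w_i>T^{-43}W$. Then $|Q|\le T^{131}$. Extend the assignment on $J$ consistently to $Q$, and keep only the parities of this extension. Let $X=(X_e)_{e\in Q}$ consist of independent states with these parities, drawn as in Lemma~\ref{lem:states} and independently of $g$. The mean of $X_e$ is $\mu_e$ if $|\mu_e|\le\frac1{10}$, and $0$ otherwise. Put
\[
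\varphi(x)=x+L_Q(X-x_Q).
\]
This affine map projects $A$ onto $\tilde A=\{x\in A:x_Q=X\}$.

The {\em head} $H_i$ consists of the $M$ bundles of $B_i\setminus Q$ with the largest $|h_{i,e}|$, or of all of $B_i\setminus Q$ if there are fewer. Let $h_i^\circ$ be the restriction of $h_i$ to $B_i\setminus(Q\cup H_i)$, and put $\alpha_i=\max(\beta_i,\max_e|h^\circ_{i,e}|)$. Then $|h_{i,e}|\ge\alpha_i$ on $H_i$, and $\alpha_i=\beta_i$ if $|H_i|<M$. An assignment to $H_i$ is {\em admissible} if it is consistent together with $X$ and the assignment on $J$.

\paragraph{Step 3: new surrogates.} Step 4 will select a set $H^*$, which is empty or is one of the heads. For an affine function $\lambda$, put
\begin{equation}\label{eq:zeta}
\zeta(\lambda)=M\max_{e\in H^*}|\lambda^S_e|+\frac M{50}\|\lambda\|+T^{-6}\sd(\lambda),
\end{equation}
where an empty maximum is $0$. This will bound the effect of Step 6 on $\lambda$. We now define surrogates, together with allowances $\zeta_i$ that do not depend on $H^*$. Probabilities in this step are over $X$ and $g$. We drop the index $i$ where no confusion can arise.

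\smallskip\noindent{\em Settled splits.} Take $\lambda=\ell\circ\varphi$, which is a surrogate once $x_Q=X$ is imposed. Put $\zeta_i=(K-T^{35})\|\ell\|+\sd(\ell)/4$. Write $g-\mu=g^S+g^\perp$ with $g^S=\Pi(g-\mu)$. Then
\[
\lambda(g)+\ip{\ell^S}{L_Qg^S_Q}=\ell(g)-\ip{\ell^S}{L_Qg^\perp_Q}+\ip{\ell^S}{L_Q(X-\mu_Q)} .
\]
By Lemma~\ref{lem:lift}, the first inner product is a centered Gaussian independent of $\lambda(g)$. The second is centered and log-concave, with standard deviation at most $2\eta\sd(\ell)$. The third is at most $2T|\ell^S|+T^{35}\|\ell\|$ except with negligible probability. This follows from Hoeffding's inequality and $\sum_{e\in Q}|\E X_e-\mu_e|\le10|\mu_F|^2$.

The first inner product is nonnegative with probability at least $\frac12$. So~\eqref{eq:shrunk} gives
\begin{equation}\label{eq:settled}
\Pr[\lambda(g)+\zeta_i>0]\le2ep_i^2+\text{negligible}.
\end{equation}
The same identity gives $\sd(\lambda)\le2\sd(\ell)$. Since $\lambda^S=\ell^S-L_Q\ell^S_Q$, we also have $\|\lambda\|\le2\|\ell\|$. Hence $\zeta(\lambda)\le\zeta_i$.

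\smallskip\noindent{\em Exact splits.} A live split is {\em exact} if $f$ agrees on $\tilde A$ with an affine function $f^\circ$ of $x_H$ alone. Take $v\in C_t$ in the main component of $G-(J\cup Q\cup H)$. By (c) and~\eqref{eq:small}, every admissible assignment extends to a point of $\tilde A\cap\X_v$. So the maximum $\kappa$ of $f^\circ$ over admissible assignments is an integer.

Put $\lambda=\psi=f-f^\circ+\kappa$. This is a surrogate for $f\le0$, and it equals $\kappa$ on $\tilde A$. Call the split {\em open} if $\kappa\ge1$.

\smallskip\noindent{\em Inexact splits.} For any other live split, let $\kappa$ be the maximum of $\ip{h_H}x$ over admissible assignments. It does not depend on $X$, since the parities of $X$ are fixed. Put
\[
\psi=\bigl(f-\ip{h_H}\cdot+\kappa\bigr)\circ\varphi .
\]
If $|H|<M$, take the surrogate $\lambda=\psi$. If $|H|=M$, let $\hat h\in\R^H$ have $\hat h_e=\alpha h_e/|h_e|$, with $\hat h=0$ if $\alpha=0$, and take
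\[
\lambda=\psi+\ip{\hat h}{\varphi(\cdot)}-M\alpha/4 .
\]
To see that this is a surrogate, let $x$ be admissible. Let $x^*$ maximize $\ip{h_e}{x^*_e}$ in each bundle of $H$ among the states with the parity of $x_e$. Then $x^*$ is admissible, and Lemma~\ref{lem:states} gives
\[
\ip{h_H-\hat h}x\le\ip{h_H-\hat h}{x^*}\le\kappa-M\alpha/4 .
\]

We next estimate the gradients. We have $\psi^S=y-L_Qy_Q$ with $y=\tau+\Pi h^\circ$. Here $|\Pi h^\circ-h^\circ|\le\eta T^{44}\alpha$ and $|y_Q|\le2T^{66}\alpha$. So $\psi^S$ vanishes on $Q$, and in every other bundle it is within $T^{-60}\alpha$ of $\tau+h^\circ$. In particular $|\psi^S|\ge|h^\circ|/2$. In the same way, $\lambda^S$ vanishes on $Q$ and is within $T^{-60}\alpha$ of $\tau+h^\circ+\hat h$ elsewhere, if $|H|=M$. Also $\sd(\lambda)\le\sd(\psi)+3\sigma\sqrt M\alpha$. Put
\[
\omega=T^{-6}\sd(\psi),\qquad \zeta_i=M\beta+M\alpha/20+\omega .
\]
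These estimates give
\begin{equation}\label{eq:allow}
\zeta(\lambda)\le\zeta_i\ \text{ if }H^*\cap B_i=\emptyset,\qquad
\zeta(\psi)\le\zeta_i\ \text{ if }H^*\cap B_i=\emptyset\text{ or }H^*=H_i .
\end{equation}

On $U\cap\R^{F\setminus(Q\cup H)}$ the linear parts of $\psi$ and $f$ agree, and they are nonzero because the split is inexact. So (R4) gives $\sd(\psi)\ge T^7/4$, and hence $\omega\ge1$.

To keep $\Theta$ small, we round $\psi$. Project $\nabla\psi$ to $U$, scale it to length $e^T/2$, round its coordinates to integers, and scale back. Let $\bar\psi$ be the affine function with this gradient and with $\bar\psi(\mu)=\psi(\mu)$. By Lemma~\ref{lem:potential}(ii),
\[
\sd(\psi-\bar\psi)\le2\sqrt{3m}\,e^{\Psi-T}\sd(\psi)\le\omega/T .
\]
So $|\psi(g)-\bar\psi(g)|\le\omega$ except with negligible probability. Call the split {\em open} if $\bar\psi(g)>1+\zeta_i+\omega$. We claim that
\begin{align}
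\Pr[\text{open and }1-\psi(g)+\zeta_i>0]&\text{ is negligible},\label{eq:turn}\\
\Pr[\text{not open and }\lambda(g)+\zeta_i>0]&=O(T^{-6}).\label{eq:band}
\end{align}

The first claim is immediate. For the second, note that when $|H|=M$ we have $\ip{\hat h}{\varphi(g)}\le3T^{17}\sqrt M\alpha\le M\alpha/20$ except with negligible probability. So, up to negligible events, the event in~\eqref{eq:band} implies
\[
\psi(g)\le1+\zeta_i+2\omega\qquad\text{and}\qquad
\psi(g)>\begin{cases}M\alpha/5-\zeta_i&\text{if }|H|=M,\\-\zeta_i&\text{if }|H|<M.\end{cases}
\]
Recall that $\alpha=\beta$ in the second case. In both cases $\psi(g)$ is confined to a fixed interval of length $O(\omega+M\beta)$. If $M\beta\le\omega$, the density bound in (F2) proves~\eqref{eq:band}.

Suppose that $M\beta>\omega$. Then $|h^\circ|\le\sd(\psi)<T^6M\beta\le T^{44}\beta/4$. It follows that $\alpha\le T^{44}\beta$ and $|B\setminus(Q\cup H)|\le T^{88}/16$. Hence $|B\cap Q|\ge T^{88}/2$.

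For fixed $g$, the value $\psi(g)$ is an affine function of $X$ with coefficient vector $h_Q+\Pi_{QQ}^{-1}y_Q$. In a bundle of $B\cap Q$, this vector is within $T^{-60}\alpha\le\beta/2$ of $h_e$, so it has norm at least $\beta/2$. By Lemma~\ref{lem:states}, the corresponding term takes two values at least $\beta/4$ apart, each with probability at least $\frac18$. By (F3), an interval of length $O(M\beta)$ has probability $O(M/T^{44})=O(T^{-6})$. This proves~\eqref{eq:band}.

\paragraph{Step 4: the new path.} Sample each live split independently with probability $\min(1,T^5w_i/W)$. Call it {\em big} if $w_i>T^{-5}W$. A big split is always sampled. It has $B_i\subseteq Q$, and so $H_i=\emptyset$.

Walk down from the root. At settled splits, follow the old path. At a live split, go to the default child, unless the split is sampled and open. In that case {\em turn} to the other child. Stop at a leaf, or just after turning at a split $j$ that is not big. Put $H^*=\emptyset$ in the first case and $H^*=H_j$ in the second. In the second case, extend $X$ to $H^*$ by an admissible assignment that attains $\kappa_j$.

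At settled splits and default moves we use the surrogates $\lambda_i$. At a turn we use $1-\psi_i$. This is a surrogate for $1-f_i\le0$, because $f_i=\psi_i$ under the extended assignment. Let $\ell_i'$ be the surrogate chosen at split $i$. We say that a split on the new path {\em fails} in each of the following cases:
\begin{enumerate}[(1)]
\item it is settled or inexact, and $\ell'_i(g)+\zeta_i>0$;
\item it is exact and open, and the walk makes the default move;
\item it is live, $B_i$ meets $H^*$, and the walk makes the default move.
\end{enumerate}
Let $\hat\Phi$ be the number of splits in the subtree at the end of the new path, plus the weight of the failing splits. Weights are as in Definition~\ref{def:stage}, and they equal $w_i$ except at turns. We bound $\E\hat\Phi$ term by term.
\begin{itemize}
\item The final subtree has at most $T^{-5}W$ splits.
\item Settled splits contribute at most $2eT^{-2}\Phi$ by~\eqref{eq:settled}, and turns contribute a negligible amount by~\eqref{eq:turn}.
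\item Splits of type (3) weigh at most $MT^{-43}W\le T^{-5}W$, because $H^*\cap Q=\emptyset$.
\item Splits that are not open and are of type (1) contribute $O(T^{-6}W)$, by~\eqref{eq:band}.
\item Open splits at which the walk makes the default move contribute at most $T^{-5}W$. Indeed, fix $X$ and $g$. Each open split that is reached and is not big stops the walk with probability $T^5w_i/W$, and the walk stops only once.
\end{itemize}
Thus $\E\hat\Phi=O(T^{-2}\Phi)$. By Markov's inequality, we can fix $X$ on $Q$ and a sample of size at most $3T^5$ so that this bound still holds, the expectation now being over $g$ alone.

The walk now has at most $3T^5+1$ possible outcomes. Each corresponds, up to a null set, to a polyhedron defined by the functions $\bar\psi_i$ of the sampled inexact splits. Draw the outcome, condition $g$ on it, and intersect $S$ with the kernels of the linear parts of all these functions. The result is a position. The conditioning raises $\E\Psi$ by the entropy of the outcome, which is at most $\ln(3T^5+1)$. As in the proof of Lemma~\ref{lem:potential}(iv), $\Theta$ increases by at most $3T^5(T+1)$.

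\paragraph{Step 5: regularization.} Pin $Q\cup H^*$. Then repeat the following, always using the threshold $T^{411}4^{-N-t-1}$ for the current value of $N$.
\begin{itemize}
\item Restore (R1) by pinning one set. This set is found by deleting offending bundles one at a time, which involves only the subspace $S$.
\item If (R2) fails for some $Y$, pin $Y$. Otherwise, if (R3) fails for some $Y$, pin $Y$ and increase $N$ by $1$. Otherwise, if (R4) fails for some $(Y,a)$, pin $Y$, slice along $a$, and increase $N$ by $1$. If all three hold, stop.
\end{itemize}
Abort after $T$ repetitions. Let $g^*$ be the final random point, and let $\mu^*$ be its mean. We show that some outcome of Steps 4 and 5 has three properties.

First, let $N_2$ count the failures of (R2). By Lemma~\ref{lem:potential}, the nonnegative quantity $\Xi=\Psi+N\ln T+N_2\ln2$ is a supermartingale during Step 5. Its expectation is therefore at most $6t\ln T+\ln(3T^5+1)$. By Markov's inequality,
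\begin{equation}\label{eq:good1}
\Xi\le6(t+1)\ln T
\end{equation}
holds at the end with probability $\Omega(1/\ln^2T)$. In that event the process does not abort.

Second, the mean of $g$ is a martingale under the $O(T)$ operations of Steps 4 and 5. Throughout, $\codim S\le T^6$. Each operation moves the mean within a subspace of dimension $O(T^6)$ that is determined before the draw. For pinning, this is because the mean does not move along $S\cap\R^Y$ or $S\cap\R^{F\setminus Y}$. By (F1), $\E|\mu^*-\mu|^2=O(T^7\sigma^2)=O(T^{29})$. So with probability $1-O(1/T)$,
\begin{equation}\label{eq:good2}
|\mu^*-\mu|\le T^{15}.
\end{equation}

Third, let $\Phi^*$ be the expectation of $\hat\Phi$ given the outcome, with $g^*$ in place of $g$ in failures of type (1). The original point $g$ equals $g^*$ plus the components subtracted while pinning. Given the outcome and $g^*$, their sum is a centered Gaussian. So an affine inequality holds at $g^*$ with at most twice the conditional probability that it holds at $g$. Hence $\E\Phi^*\le2\E\hat\Phi$, and with probability $1-O(1/T)$,
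\begin{equation}\label{eq:good3}
\Phi^*\le\Phi/T .
\end{equation}

Fix an outcome that satisfies \eqref{eq:good1}, \eqref{eq:good2} and~\eqref{eq:good3}. Use primes for the data of its position, and let $Y=J'\setminus J$. The bounds on $\codim S'$ and $\Theta'$ in (b) hold at time $t+1$. By Lemma~\ref{lem:potential}(iv), at most $T^{407}$ bundles were pinned for (R1). At most $T^{133}$ were pinned for (R2), and at most $q/4+q/16+\dots=q/3$ for (R3) and (R4). Hence
\[
|Y|\le q .
\]

\paragraph{Step 6: translation.} The map $\varphi$ acts as a translation on the support of $g^*$, and $\ell_i'(\varphi(g^*))=\ell_i'(g^*)$ for every $i$. Let $\xi=\varphi(\mu^*)$. Then $\xi_Q=X_Q$, and $\xi$ differs from $\mu^*$ by at most $1$ in norm outside $Q$. So $|\xi_{F\setminus Q}|\le T^{17}$.

The new random point will be
\[
g'=\varphi(g^*)+y_1+y_2+y_3,
\]
where $y_1,y_2,y_3\in U$ vanish on $Q$. Translation does not affect regularity or the potentials. By Lemma~\ref{lem:candidates}, we can choose $v\in C_{t+1}$ in the main component of $G-J'$. Put $Y_1=Q\cup H^*$.

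\smallskip\noindent{\em Large coordinates.} Let $z$ equal $X-\xi$ on $Y_1$, and $-\xi_e$ on those $e\in Y\setminus Y_1$ with $|\xi_e|>\frac1{10}$. These are at most $T^{132}$ bundles in all. Let $y_1\in S$ be the lift of $z$ from this set given by Lemma~\ref{lem:lift}. We have $\sum_{e\in H^*}|z_e|\le M$, and the other bundles contribute at most $10T^{34}\le M/100$ to $\sum_e|z_e|$. So $|y_1-z|\le1$, and every affine function $\lambda$ satisfies
\begin{equation}\label{eq:y1}
|\ip{\nabla\lambda}{y_1}|\le M\max_{e\in H^*}|\lambda^S_e|+\frac M{100}\|\lambda\|+T^{-8}\sd(\lambda).
\end{equation}

\smallskip\noindent{\em Rounding the pinned bundles.} Draw a point $x\in\X_v$ as follows. It agrees with the chosen assignment on $J\cup Y_1$. Its pattern of parities is uniform among the patterns of such points. Given the parities, the remaining bundles are independent states, with mean $(\xi+z)_e$ on $Y\setminus Y_1$ and mean $0$ elsewhere. We claim that
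\begin{equation}\label{eq:extend}
\Pr[\,\text{some point of }A\cap\X_v\text{ agrees with }x\text{ on }Y\,]\ge\frac1{2T}.
\end{equation}

By (c) and~\eqref{eq:small}, some $x^\circ\in A\cap\X_v$ agrees with $X$ on $Y_1$. Then $x-x^\circ\in\Lambda(F\setminus Y_1)$. Let $\mathcal G$ be the image of this lattice in $\Lambda(F)/(\Lambda(U)+\Lambda(F\setminus Y))$. By~\eqref{eq:large}, $|\mathcal G|<T$. The event in~\eqref{eq:extend} says that $x-x^\circ$ vanishes in $\mathcal G$. So it suffices to show that $|\E\chi(x-x^\circ)|$ is negligible for every nontrivial character $\chi$ of $\mathcal G$.

Let $Y_2$ be the set of $e\in F\setminus Y_1$ for which $\chi$ is nontrivial on $\Lambda(\{e\})$. This lattice is generated by the differences of the four states of either parity.
\begin{itemize}
\item Suppose that $|Y_2|\ge T^3$. Given the parities, each bundle of $Y_2$ contributes a factor of modulus $1-\Omega(T^{-2})$, since the values of $\chi$ are roots of unity of order less than $T$. The product is negligible.
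\item Suppose that $|Y_2|<T^3$. Then~\eqref{eq:small}, applied to $Y_1\cup Y_2$, gives $y\in\Lambda(F\setminus(Y_1\cup Y_2))$ with $\chi(y)\ne1$. Add the parities of $y$ to those of $x$, and redraw the states outside $J\cup Y_1\cup Y_2$. This preserves the law of $x$ and multiplies $\chi(x-x^\circ)$ by $\chi(y)$. So the expectation is $0$.
\end{itemize}
This proves~\eqref{eq:extend}.

Put $\rho=(x-\xi-y_1)_Y$ and $y_2=\Sigma_{\cdot Y}\Sigma_{YY}^{-1}\rho$. Then $y_2\in U$, and $\xi+y_1+y_2$ agrees with $x$ on $Y$. Given the parities, $\rho$ is a vector with independent centered bundles plus a fixed vector of norm at most $1$. By~\eqref{eq:large}, $\ip{\nabla\lambda}{y_2}=\ip a\rho$ for a vector $a$ with $|a|\le(T/\sigma)\sd(\lambda)$. So, except with negligible probability,
\begin{equation}\label{eq:y2}
|\ip{\nabla\ell'_i}{y_2}|\le2T^{-8}\sd(\ell_i')\quad\text{for all }i.
\end{equation}

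On $\R^F$, the matrix $\sigma^2I-\Sigma$ has rank at most $\codim S\le T^6$. So the linear map from $\rho$ to the part of $y_2$ outside $Y$ has rank at most $T^6$. Its norm is at most $T$, by~\eqref{eq:large} and (F1). Apply Hoeffding's inequality to its singular directions. Except with negligible probability, this part of $y_2$ has norm at most $2T^5$. Fix an $x$ that satisfies both estimates and the event in~\eqref{eq:extend}. Its restriction to $J'$ is consistent.

\smallskip\noindent{\em Moving to a lattice subspace.} Let $U_Y=U\cap\R^{F\setminus Y}$. It contains $U'$, and $\dim(U_Y/U')\le\codim U'\le6R$. Give $U$ the Euclidean norm whose dual norm is $\sd$, and give $U_Y/U'$ the induced norm.

Consider the image of $\Lambda(U_Y)$ in $U_Y/U'$. The length of a nonzero dual vector is the least value of $\sd$ over its linear extensions to $U$. Each extension is nonzero and integer valued on $\Lambda(U_Y)$, so this length is at least $T^7/4$ by (R4). By (F4), the covering radius is at most $12RT^{-7}\le T^{-6}/2$.

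By~\eqref{eq:extend}, the affine space $\xi+y_1+y_2+U_Y$ meets $\X_v$. Hence there is $y_3\in U_Y$ such that $A'=\xi+y_1+y_2+y_3+U'$ meets $\X_v$, and
\begin{equation}\label{eq:y3}
|\ip{\nabla\lambda}{y_3}|\le T^{-6}\sd(\lambda)/2\quad\text{for every affine }\lambda .
\end{equation}
In particular $|y_3|\le\sigma$. All terminals in $C_{t+1}$ are $U'$-equivalent, so $A'$ meets $\X_{v'}$ for every $v'\in C_{t+1}$. This establishes (c). On the free bundles, the mean has moved by at most $T^{15}+2+2T^5+\sigma\le T^{16}$. So (a) and (b) hold as well.

\smallskip\noindent{\em The new cost.} Let $K'=K/500\le M/100$, and let $\|\cdot\|'$ be defined by $S'$. Since $S'\subseteq S$, the vector $\lambda^{S'}$ is the projection of $\lambda^S$ onto $S'$. Condition (R1) for $S'$ then gives
\[
\|\lambda\|'\le\|\lambda\|+2T^{-200}|\lambda^S|.
\]
Combining this with \eqref{eq:zeta}, \eqref{eq:y1}, \eqref{eq:y2} and~\eqref{eq:y3}, we obtain
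\[
\ell_i'(g')+K'\|\ell_i'\|'\le\ell_i'(g^*)+\zeta(\ell_i').
\]

For settled splits, $\zeta(\ell_i')\le\zeta_i$ by Step 3. For inexact splits not of type (3), the same holds by~\eqref{eq:allow}. This includes the turns, since each turn is either big, so that $B_i\cap H^*=\emptyset$, or has $H_i=H^*$. The new risk of any of these splits is therefore at most the probability that it fails at $g^*$.

The surrogate of an exact split is constant on $\tilde A\supseteq A'$. This constant is $\kappa_i$ for a default move and $1-\kappa_i$ for a turn. Since $\kappa_i$ is an integer, the risk is $0$ unless the split fails. Splits of type (2) or (3) are counted in $\Phi^*$ with their full weight. So the new cost is at most $\Phi^*\le\Phi/T$. \qed

\subsection{Proof of Theorem~\ref{thm:tight}}
For the upper bound we use the theorem of Dadush and Tiwari~\cite{DT}. It states that the Tseitin system of an $n$-vertex graph of maximum degree $d$ has a Chv\'atal-Gomory proof of length $2^d(nd)^{O(\log n)}$. Parallel edges can first be subdivided, which only duplicates variables. Such a proof is a split cut proof. It is also a branch-and-bound proof in which one child of every split is empty.

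The lower bound in (i) is Theorem~\ref{thm:main} with $k=1$.

For (ii) we use a theorem of Frieze and Zhao~\cite{FZ}. There are constants $c_1,c_2>0$ such that, for large constant $d$, a random $d$-regular graph $G'$ has the following property with probability $1-o(1)$. Any family of at most $c_1dn/\log_dn$ pairs of vertices, in which no vertex occurs more than $c_2d$ times, can be joined by edge-disjoint paths.

Let $G$ be the square grid of side $\lfloor n^{1/4}\rfloor$, and identify its vertices with distinct vertices of $G'$. Represent the edges of $3G$ by edge-disjoint paths in $G'$. Fix a vertex $v_0$ of $G$, and a 0/1 point $x^\circ$ that satisfies all congruences of $G'$ except the one at $v_0$. Let $b'$ be the indicator function of $v_0$ on $V(G)$.

Map $y\in\R^{E(3G)}$ to $x\in\R^{E(G')}$ as follows. If $e$ lies on the path that represents the edge $a$, put $x_e=y_a$ when $x^\circ_e=0$, and $x_e=1-y_a$ when $x_e^\circ=1$. On all other edges put $x_e=x^\circ_e$. This map is affine and integral.

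A 0/1 point that satisfies the congruence of $(3G,b')$ at a vertex is mapped to one that satisfies the congruence of $(G',b)$ there. At vertices outside $G$, the image of every 0/1 point satisfies the congruence. Since $P=P_1$, the map sends $P(3G,b')$ into $P(G',b)$.

Splits pull back to splits. So a branch-and-bound proof for $P(G',b)$ yields one of no larger size for $P(3G,b')$, and Theorem~\ref{thm:main} applies. \qed

\begin{thebibliography}{99}\small
\bibitem{Banaszczyk} W. Banaszczyk. New bounds in some transference theorems in the geometry of numbers. {\em Math. Ann.}, 296, 1993.
\bibitem{BCDJ1} A. Basu, M. Conforti, M. Di Summa, and H. Jiang. Complexity of branch-and-bound and cutting planes in mixed-integer optimization. {\em Math. Program.}, 198, 2023.
\bibitem{BCDJ2} A. Basu, M. Conforti, M. Di Summa, and H. Jiang. Complexity of branch-and-bound and cutting planes in mixed-integer optimization -- II. {\em Combinatorica}, 42, 2022. arXiv:2011.05474.
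\bibitem{Beame} P. Beame, N. Fleming, R. Impagliazzo, A. Kolokolova, D. Pankratov, T. Pitassi, and R. Robere. Stabbing planes. In {\em ITCS}, 2018. arXiv:1710.03219.
\bibitem{BL} H. J. Brascamp and E. H. Lieb. On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems. {\em J. Funct. Anal.}, 22, 1976.
\bibitem{BGHMP} J. Buresh-Oppenheim, N. Galesi, S. Hoory, A. Magen, and T. Pitassi. Rank bounds and integrality gaps for cutting planes procedures. {\em Theory Comput.}, 2, 2006.
\bibitem{CCT} W. Cook, C. R. Coullard, and G. Tur\'an. On the complexity of cutting-plane proofs. {\em Discrete Appl. Math.}, 18, 1987.
\bibitem{DT} D. Dadush and S. Tiwari. On the complexity of branching proofs. In {\em CCC}, 2020. arXiv:2006.04124.
\bibitem{DGGM} S. Dantchev, N. Galesi, A. Ghani, and B. Martin. Depth lower bounds in Stabbing Planes for combinatorial principles. {\em Log. Methods Comput. Sci.}, 20(1), 2024.
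\bibitem{DDM} S. S. Dey, Y. Dubey, and M. Molinaro. Lower bounds on the size of general branch-and-bound trees. arXiv:2103.09807, 2021.
\bibitem{Fleming} N. Fleming, M. G\"o\"os, R. Impagliazzo, T. Pitassi, R. Robere, L.-Y. Tan, and A. Wigderson. On the power and limitations of branch and cut. {\em Theory Comput.}, 22(2), 2026.
\bibitem{FZ} A. M. Frieze and L. Zhao. Optimal construction of edge-disjoint paths in random regular graphs. {\em Combin. Probab. Comput.}, 9, 2000.
\bibitem{GP} M. Gl\"aser and M. E. Pfetsch. Sub-exponential lower bounds for branch-and-bound with general disjunctions via interpolation. arXiv:2308.04320, 2023.
\bibitem{GPW} M. G\"o\"os, T. Pitassi, and T. Watson. Query-to-communication lifting for BPP. In {\em FOCS}, 2017.
\bibitem{HW} D. J. Harvey and D. R. Wood. Parameters tied to treewidth. {\em J. Graph Theory}, 84, 2017.
\bibitem{Jeroslow} R. G. Jeroslow. On defining sets of vertices of the hypercube by linear inequalities. {\em Discrete Math.}, 11, 1975.
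\bibitem{LV} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. {\em Random Structures Algorithms}, 30, 2007.
\bibitem{Pudlak} P. Pudl\'ak. Lower bounds for resolution and cutting plane proofs and monotone computations. {\em J. Symbolic Logic}, 62, 1997.
\bibitem{Rogozin} B. A. Rogozin. An estimate for concentration functions. {\em Theory Probab. Appl.}, 6, 1961.
\bibitem{Servedio} R. A. Servedio. Every linear threshold function has a low-weight approximator. {\em Comput. Complexity}, 16, 2007.
\bibitem{Tseitin} G. S. Tseitin. On the complexity of derivation in propositional calculus. In {\em Studies in Constructive Mathematics and Mathematical Logic, Part II}, 1968.
\bibitem{Urquhart} A. Urquhart. Hard examples for resolution. {\em J. ACM}, 34, 1987.
\end{thebibliography}

\end{document}
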